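\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\dv{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{Thm}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\begin{document}
\title[Almost conformal maps and mean curvature flow]
{Compactness of a class of almost conformal mappings and applications to
mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost conformal maps with bounded energy and $L^1$ bounded
tension subconverge to integral varifolds. There is no restriction on the
dimension, the codimension, or the topology and conformal structure of the
domains. The underlying estimate also gives a sharp, conformally invariant
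bound for the Jacobian of a map by its tension. We apply the compactness
theorem to show that (a) Dziuk's time discretization of the mean curvature
flow of surfaces subconverges, through all singularities and in every
codimension, to an integral Brakke flow; (b) the same holds in every
dimension for a scheme in which each step is a strictly convex
minimization; (c) the limit carries cycles continuously, and agrees with
the classical flow while the latter is smooth and embedded.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed surface and $f:M\to\R^n$ an immersion with induced
metric $g$. One step of length $h$ in Dziuk's scheme \cite{D} for the mean
curvature flow replaces $f$ by the solution $F$ of the linear equation
\begin{equation}\label{dziuk}
\frac{F-f}{h}=\Delta_gF .
\end{equation}
The Dirichlet energy dominates the area, with equality for conformal maps,
so the step does not increase the area, whatever the value of $h$ (cf.\
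\cite{P-P,B-G-N}).

The error analysis of this scheme and its relatives \cite{Li,B-L,K-L-L}
compares the approximation with a given smooth solution, and therefore
ends at the first singularity. Weak solutions beyond singularities have
been constructed by other methods, by Brakke \cite{Br}, Ilmanen \cite{I2},
Kim and Tonegawa \cite{K-T}, and Schulze and White \cite{S-W}. The
minimizing movements of \cite{A-T-W,L-S}, whose relation to Brakke flows
is studied in \cite{DG-S}, are defined for boundaries of sets. We are
concerned with two questions. Does the iteration of \eqref{dziuk} still
converge to a mean curvature flow after singularities have formed? Is
there a minimizing movement with this property in every dimension and
codimension?

The main difficulty is compactness. Equation \eqref{dziuk} controls the
Laplacian of $F$ in the metric of the previous step. It gives no bound for
the first variation of the image of $F$, so Allard's integral compactness
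theorem \cite{A1} does not apply. Besides the equation, we know only that
$F$ is almost conformal in an integral sense, with respect to a conformal
structure over which we have no control. The first part of the paper shows
that this information suffices.

Throughout, $2\le m\le n$ and $m'=m/(m-1)$. For a linear map $\xi$ from a
Euclidean $m$-space to $\R^n$, put
$$
e(\xi)=\Big(\frac{|\xi|^2}{m}\Big)^{\frac m2},\qquad
a(\xi)=\Big(\frac{|\xi|^2}{m}\Big)^{\frac m2-1},\qquad
J(\xi)=\sqrt{\det\xi^T\xi},
$$
with $a\equiv1$ if $m=2$. The gradient of $e$ is $a(\xi)\xi$. We have
$J\le e$, with equality exactly when $\xi$ is conformal or zero.

\begin{defi}
An {\em $m$-polyhedron} is a finite simplicial complex $M$ whose maximal
simplices have dimension $m$. Closed manifolds are included by
triangulation. A {\em metric} $g$ on $M$ is a measurable Riemannian metric
on the $m$-simplices that is uniformly comparable to a flat one. We write
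$dv_g$ for its volume, and $W^{1,m}(M,\R^n)$ for the closure of the
Lipschitz maps in the $W^{1,m}$ norm. A map $f$ in this space has
{\em tension} $\tau$ if
\begin{equation}\label{tension}
\int_Ma(df)\,\langle df,dY\rangle\,dv_g=-\int_M\tau\cdot Y\,dv_g
\end{equation}
for all Lipschitz $Y:M\to\R^n$. Its {\em varifold} and {\em area measure}
are
$$
V_f(\psi)=\int_M\psi(f,P(df))\,J(df)\,dv_g,\qquad
\mu_f=f_*(J(df)\,dv_g),
$$
where $P(\xi)$ is the orthogonal projection onto a measurably chosen
$m$-plane containing the image of $\xi$. Neither depends on $g$.
\end{defi}

On a surface, $\tau=\Delta_gf$. In every dimension, the integrals of
$e(df)$ and of $|\tau|$ are conformally invariant. The main result of the
first part is the following.

\begin{Thm}\label{compact}
Let $(M_k,g_k)$ be $m$-polyhedra, and let $f_k\in W^{1,m}(M_k,\R^n)$ have
tension $\tau_k\in L^1$. Suppose that
$$
\sup_k\int_{M_k}\big(e(df_k)+|\tau_k|\big)\,dv_{g_k}<+\infty,\qquad
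\int_{M_k}\big(e(df_k)-J(df_k)\big)\,dv_{g_k}\to0 .
$$
Then a subsequence of $V_{f_k}$ converges to an integral $m$-varifold $V$,
and along this subsequence
\begin{equation}\label{deltaV}
\delta V(X)=-\lim_{k\to\infty}\int_{M_k}\tau_k\cdot X(f_k)\,dv_{g_k},
\qquad X\in C^1_c(\R^n,\R^n).
\end{equation}
\end{Thm}

For conformal immersions this is Allard's theorem. For surfaces of fixed
genus, almost conformal maps whose tension tends to zero in $L^2$ were
studied by Rupflin, Topping and Zhu \cite{R-T-Z}, by analysis on the
domain. That analysis is not available here, and we work in the target. We
project the stress of the map to $m$-planes, where conformal invariance
makes its determinant dominate the number of sheets, and apply Serre's
inequality \cite{Se} for positive tensors. Projections have been used for
Michael--Simon inequalities in \cite{C,DP-P,F-T}. The same estimate gives
a sharp inequality which is independent of the domain. Let $\omega_m$ be
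the volume of the unit $m$-ball, and let $\|\cdot\|$ denote total
variation.

\begin{Thm}\label{sharp}
Let $M$ be a closed oriented Riemannian $m$-manifold, and $f:M\to\R^m$ a
Lipschitz map whose tension $\tau$ is a finite measure. Then
\begin{equation}\label{sharp1}
m\,(2\omega_m)^{\frac1m}\Big(\int_M|\det df|\,dv_g\Big)^{\frac{m-1}m}
\le\|\tau\|.
\end{equation}
When $m=2$ we also have
\begin{equation}\label{sharp2}
\int_M|df^1\wedge df^2|\le\frac18\,\|\Delta f^1\|\,\|\Delta f^2\|.
\end{equation}
Both constants are optimal on every such $M$.
\end{Thm}

For logarithms of meromorphic functions, \eqref{sharp2} is closely related
to the bound of Passare and Rullg{\aa}rd \cite{P-R} for the area of an
amoeba.

In the second part of the paper we apply Theorem \ref{compact} to the mean
curvature flow. Fix an $m$-polyhedron $M$, a Lipschitz map
$f_0:M\to\R^n$, and a closed ball $B$ containing its image.

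\begin{defi}\label{scheme}
A {\em discrete flow} from $f_0$ with step $h\in(0,1)$ is a sequence of
Lipschitz maps $f_k:M\to B$ and metrics $g_k$, $k\ge0$, with the following
properties. First,
\begin{equation}\label{tol1}
g_k\ge f_k^*g_{euc},\qquad \int_M(1-J(df_k))\,dv_{g_k}\le h^2 .
\end{equation}
Second, if $F_k$ is the minimizer in $W^{1,m}(M,\R^n)$ of
\begin{equation}\label{functional}
\int_M\Big(e(dF)+\frac{|F-f_k|^2}{2h}\Big)dv_{g_k},
\end{equation}
then, with norms taken in $g_k$,
\begin{multline}\label{tol2}
\int_M|f_{k+1}-F_k|\,(1+|dF_k|)^m\,dv_{g_k}\\
+\int_M|df_{k+1}-dF_k|\,(1+|dF_k|+|df_{k+1}|)^{m-1}\,dv_{g_k}\le h^2 .
\end{multline}
\end{defi}

When $F_k$ is a $C^1$ immersion, one may take $f_{k+1}=F_k$ and
$g_{k+1}=F_k^*g_{euc}$. For $m=2$ this is exactly \eqref{dziuk}. The
tolerances $h^2$ allow the scheme to continue when $F_k$ is not an
immersion.

\begin{defi}
A family of finite measures $(\mu_t)_{t\ge0}$ is an {\em integral Brakke
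flow} if the following hold. For a.e.\ $t$, $\mu_t$ is the weight of an
integral $m$-varifold with first variation $-H\mu_t$. We have
$\int_0^\infty\!\int|H|^2d\mu_t\,dt<\infty$. For all $0\le s<t$ and all
smooth $\varphi\ge0$ with compact support in $\R^n\times[0,\infty)$,
\begin{equation}\label{brakke}
\mu_t(\varphi(\cdot,t))-\mu_s(\varphi(\cdot,s))\le\int_s^t\!\!\int
\big(-\varphi|H|^2+H\cdot\nabla^\perp\varphi+\partial_t\varphi\big)\,
d\mu_r\,dr .
\end{equation}
\end{defi}

Inequality \eqref{brakke} permits a flow to vanish instantly. Assertion
(2) below excludes this. We write $\mathcal F$ for the flat norm.

\begin{Thm}\label{flow}
Discrete flows from $f_0$ exist for every $h$. Take any sequence of them
with $h\to0$, and put $f^h_t=f_{\lfloor t/h\rfloor}$. Along a subsequence:

{\rm(1)} For every $t\ge0$, the area measures of $f^h_t$ converge to a
measure $\mu_t$, and $(\mu_t)$ is an integral Brakke flow with
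$\mu_0=\mu_{f_0}$.

{\rm(2)} Let $Z$ be a simplicial $m$-cycle of $M$ over $\Z$ or $\Z/p$,
whose coefficients have absolute value at most $q$. For every $t$, the
cycles $(f^h_t)_\#Z$ converge in the flat norm to a cycle $T_t$. Its mass
measure is at most $q\mu_t$, and
$$
\mathcal F(T_t-T_s)\le C(m)\,q\,\mu_0(\R^n)\,|t-s|^{1/2}.
$$

{\rm(3)} Suppose that $f_0$ is a smooth embedding of a closed manifold,
and that its classical mean curvature flow $M_t$ is smooth and embedded on
$[0,T_*)$. Then $\mu_t$ is the area measure of $M_t$ for all $t<T_*$. In
particular, no subsequence is needed for these times.
\end{Thm}

The existence of Brakke flows from cycles is known \cite{I2,S-W}. What is
new in Theorem \ref{flow} is the convergence of the scheme, with no
hypothesis on the limit. We do not treat the discretization in space. For
$m\ge3$ our step is nonlinear, and we make no claim about the linear
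equation \eqref{dziuk} in those dimensions.

\section{Projected stress - density bound and integrality}

In this section we prove Theorems \ref{compact} and \ref{sharp}. Volume
elements on the domain are omitted.

\subsection{The stress and the number of sheets}

Define the $n\times n$ matrix
$$
S(\xi)=a(\xi)\,\xi\xi^T\ge0,\qquad\operatorname{tr}S(\xi)=m\,e(\xi).
$$
The functions $S$, $JP$, $e$ and $J$ are continuous and homogeneous of
degree $m$, and $S=JP$ wherever $e=J$. By compactness of $\{|\xi|=1\}$,
for every $\epsilon>0$ there is $C_\epsilon$ with
\begin{equation}\label{almost}
|S-JP|\le\epsilon\,e+C_\epsilon(e-J).
\end{equation}
If $\tau\in L^1$, then \eqref{tension} extends to all bounded
$Y\in W^{1,m}$ by approximation. Taking $Y=X(f)$ gives
\begin{equation}\label{stress}
\int_MS(df):DX(f)=-\int_M\tau\cdot X(f),\qquad X\in C^1_c(\R^n,\R^n).
\end{equation}
This also holds when $f$ is Lipschitz and $\tau$ is a measure.

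After a null set is discarded, $M$ is a countable union of sets on which
$f$ is Lipschitz, so the area formula applies. Let $\pi$ be the orthogonal
projection onto an $m$-plane $T$. For $\varphi\ge0$ put
$$
N_\varphi(y)=\sum_{p:\ \pi f(p)=y}\varphi(f(p)),\qquad y\in T.
$$

\begin{pro}\label{sheets}
Let $f$ satisfy \eqref{stress}, let $0\le\varphi\in C^1_c(\R^n)$, and let
$L\subset T$ be a convex body. Then
$$
m|L|^{\frac1m}\|N_\varphi\|_{L^{m'}(T)}\le\sup_{X\in C^1(T,L)}
\Big|\int_MX(\pi f)\cdot\big(\varphi(f)\tau+S(df)\nabla\varphi(f)\big)
\Big| .
$$
\end{pro}

\begin{proof}
Consider the compactly supported measure
$A=(\pi f)_*\big(\varphi(f)\,\pi S(df)\pi\,dv_g\big)$ on $T$. Its values
are nonnegative symmetric endomorphisms of $T$. Applying \eqref{stress} to
the field $\varphi\,X\circ\pi$, we get
\begin{equation}\label{divA}
\int_TDX:dA=-\int_MX(\pi f)\cdot
\big(\varphi(f)\tau+S(df)\nabla\varphi(f)\big).
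\end{equation}
By the area formula, the density $A_0$ of the absolutely continuous part
of $A$ satisfies
$$
A_0(y)\ge\sum_{\pi f(p)=y}\varphi(f(p))\,
\frac{\pi S(df_p)\pi}{J(\pi\,df_p)}\quad\text{for a.e. }y .
$$
Since $a(\xi)=e(\xi)^{1-2/m}\ge J(\pi\xi)^{1-2/m}$, we have
$$
\big({\det}_T\,\pi S(\xi)\pi\big)^{1/m}=a(\xi)\,J(\pi\xi)^{2/m}
\ge J(\pi\xi).
$$
Minkowski's determinant inequality now gives
$(\det A_0)^{1/m}\ge N_\varphi$. The claim follows from \eqref{divA} and
Lemma \ref{serre}.
\end{proof}

\begin{cor}\label{sobolev}
Under the same assumptions,
$$
\|\varphi\|_{L^{m'}(\mu_f)}\le C(m,n)\int_M
\big(\varphi(f)|\tau|+|\nabla\varphi(f)|\,e(df)\big).
$$
\end{cor}

\begin{proof}
Take $L$ to be the unit ball. By the area formula,
$\int_M\varphi(f)^{m'}J(\pi\,df)\le\int_TN_\varphi^{m'}$. Sum over the
coordinate $m$-planes and use $J(\xi)\le\sum_\pi J(\pi\xi)$.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}

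Take $n=m$ and $\varphi=1$ near $f(M)$, so that $N=N_\varphi$ counts
preimages. Every $m$-form on $\R^m$ is exact, so by Stokes' theorem the
signed number of preimages of a.e.\ point is zero. Thus $N$ is even a.e.,
and
$$
\int_{\R^m}N^{m'}\ge2^{\frac1{m-1}}\int_{\R^m}N
=2^{\frac1{m-1}}\int_M|\det df| .
$$
Proposition \ref{sheets} with $L$ the unit ball gives \eqref{sharp1}. For
$m=2$ and $L=[-\alpha,\alpha]\times[-\alpha^{-1},\alpha^{-1}]$, it gives
$4\|N\|_{L^2}\le\alpha\|\Delta f^1\|+\alpha^{-1}\|\Delta f^2\|$.
Minimizing over $\alpha>0$ proves \eqref{sharp2}.

To see that \eqref{sharp1} is optimal, let $f(x)=x$ for $|x|\le1$ and
$f(x)=x/|x|^2$ for $|x|\ge1$. Off the unit sphere, $f$ is conformal, so
$a(df)\,df=\pm\operatorname{cof}df$ is divergence free. Across the sphere,
$a\,\partial_rf$ has a jump of length $2$. Hence $\|\tau\|=2m\omega_m$ and
$\int|\det df|=2\omega_m$, which is equality. Cutting $f$ off in
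$R<|x|<2R$ adds tension $O(R^{1-m})$. Transplant the resulting map to a
ball of $M$ whose radius tends to zero. The rescaled metrics converge
smoothly to the flat one, so both sides of \eqref{sharp1} converge. Now
let $R\to\infty$.

For \eqref{sharp2}, take $f^1=\log|z|$ and $f^2=\log|\zeta|$ on the
Riemann sphere, where $\zeta=(1+z)/(1-z)$. Both Laplacians have total
variation $4\pi$. The map $(\arg z,\arg\zeta)$ has the same Jacobian as
$f$, and it sends each of the half-planes $\pm\operatorname{Im}z>0$
bijectively onto a square of side $\pi$. Hence
$\int|df^1\wedge df^2|=2\pi^2=(4\pi)^2/8$. Truncation at large heights
makes $f$ Lipschitz and preserves $\|\Delta f^i\|$. Move a regular point
to infinity by a M\"obius transformation, subtract the value of $f$ there,
and cut off and transplant as before. \qed

\subsection{Proof of Theorem \ref{compact}}

Passing to a subsequence, we may assume that $V_{f_k}\to V$ and
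$\nu_k:=(f_k)_*(|\tau_k|\,dv_{g_k})\to\nu$ as Radon measures. Let $\mu$ be
the weight of $V$. By \eqref{almost} we have $\int|S-JP|(df_k)\to0$, so
\eqref{stress} implies \eqref{deltaV}. In particular $V$ has bounded first
variation.

\smallskip
{\bf Step 1.} We prove that $V$ is rectifiable.

The measures $(f_k)_*(e(df_k)\,dv_{g_k})$ also converge to $\mu$. Hence
Corollary \ref{sobolev} gives
\begin{equation}\label{limitsob}
\|\varphi\|_{L^{m'}(\mu)}\le C\Big(\int\varphi\,d\nu
+\int|\nabla\varphi|\,d\mu\Big).
\end{equation}
By the differentiation theorem for measures, for $\mu$-a.e.\ $x$ there is
$K<\infty$ such that
\begin{equation}\label{good}
\nu(B_r(x))\le K\mu(B_r(x))\quad\text{and}\quad\mu(B_r(x))>0
\quad\text{for all small }r.
\end{equation}
Put $\beta(r)=\mu(B_r(x))$. Radial test functions in \eqref{limitsob}
yield $\beta^{1-1/m}\le C(\beta'+K\beta)$ for a.e.\ small $r$. If
$\beta(r)\to0$ as $r\to0$, the last term can be absorbed. Then
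$(\beta^{1/m})'\ge c>0$, and $\beta(r)\ge(cr)^m$ because $\beta$ is
monotone. If $\beta(r)\not\to0$, this bound is trivial. So $\mu$ has
positive lower $m$-density $\mu$-a.e., and $V$ is rectifiable by Allard's
rectifiability theorem \cite{A1}.

\smallskip
{\bf Step 2.} We reduce to the case of a plane.

At $\mu$-a.e.\ $x$, the dilations of $V$ about $x$ converge to an
$m$-plane $T$ with constant multiplicity $\theta\in(0,\infty)$, and
\eqref{good} holds. Consequently $r^{1-m}\nu(B_r(x))\to0$. We must show
that $\theta$ is an integer.

Replacing $f_k$ by $(f_k-x)/r$ multiplies $e$ and $J$ by $r^{-m}$, and
$\tau_k$ by $r^{1-m}$. Let $r_i\to0$ and choose $k_i$ large enough. We
obtain a new sequence, still denoted by $f_k$, such that $V_{f_k}$
converges to $T$ with multiplicity $\theta$, $\nu_k\to0$ on compact sets,
and $\int(e-J)(df_k)\to0$.

\smallskip
{\bf Step 3.} We prove that $\theta$ is an integer.

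Let $\pi$ be the projection onto $T$, and $U$ the open unit ball of $T$.
Choose $\chi\in C^1_c(T^\perp,[0,1])$ equal to $1$ near $0$, and regard it
as a function on $\R^n$. On $U$, put
$$
N_k(y)=\sum_{\pi f_k(p)=y}\chi(f_k(p)),\qquad
A_k=(\pi f_k)_*\big(\chi(f_k)\,\pi S(df_k)\pi\,dv_{g_k}\big).
$$
We have $J(\pi\xi)=J(\xi)\,j(P(\xi))$, where $j$ is a continuous function
on the Grassmannian with $j(\pi)=1$. So the area formula and the varifold
convergence give $N_k\,dy\to\theta\,dy$ weakly. If $I$ is the identity of
$T$, the total variation of $A_k-N_kI\,dy$ on $U$ is at most
$$
\int_{\{\pi f_k\in U\}}\chi(f_k)\Big(|S-JP|
+J\,\big|\pi P\pi-j(P)I\big|\Big)(df_k).
$$
This tends to zero, by \eqref{almost} and the varifold convergence. As in
\eqref{divA}, the total variation of $\dv A_k$ on $U$ is at most
$$
\int_{\{\pi f_k\in U\}}\big(\chi(f_k)|\tau_k|
+m\,|\nabla\chi(f_k)|\,e(df_k)\big).
$$
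This tends to zero as well, since $\nabla\chi$ vanishes near $T$. By Lemma
\ref{constancy}, $N_k\to\theta$ locally in measure on $U$.

The function $N_k$ is an integer outside the image of
$\{0<\chi(f_k)<1\}$ under $\pi f_k$. The part of this image lying in $U$
has measure at most $\mu_{f_k}(\pi^{-1}(U)\cap\{0<\chi<1\})$, which tends
to zero. Therefore $\theta\in\Z$. \qed

\section{Discrete flows and proof of Theorem \ref{flow}}

The functional \eqref{functional} is strictly convex and coercive, so it
has a unique minimizer $F_k$. Composition with the nearest point
projection onto $B$ does not increase it, so $F_k$ takes values in $B$.
Lipschitz maps into $B$ approximate $F_k$ in $W^{1,m}$ and a.e., so
\eqref{tol2} can be arranged. Finally \eqref{tol1} holds for
$g_k=f_k^*g_{euc}+\epsilon g$, where $g$ is any metric and $\epsilon>0$ is
small. Thus discrete flows exist.

\subsection{Energy estimate and conformality defect}

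Fix $t_*<\infty$, and put $\Lambda=\mu_{f_0}(\R^n)$. Sums run over
$0\le k\le t_*/h$. Constants $C$ may depend on $m$, $n$, $B$, $\Lambda$,
$t_*$ and a test function, but not on $h$ or $k$. At step $k$, norms and
integrals refer to $g_k$. We write
$$
\xi=df_k,\qquad\eta=dF_k,\qquad w_k=F_k-f_k,\qquad u_k=w_k/h .
$$
The Euler--Lagrange equation says that $F_k$ has tension $u_k$:
\begin{equation}\label{EL}
\int a(\eta)\langle\eta,dY\rangle=-\int u_k\cdot Y,\qquad
Y\in W^{1,m}(M,\R^n).
\end{equation}
Define
$$
D_k=e(\xi)-e(\eta)+a(\eta)\langle\eta,\eta-\xi\rangle,\qquad
R_k=\sqrt{D_k}+D_k+1-J(\xi).
$$
The Hessian of $e$ at $\xi$ is comparable to $|\xi|^{m-2}$ times the
identity. Taylor's formula therefore gives
\begin{equation}\label{bregman}
c\,(|\xi|+|\eta|)^{m-2}|\eta-\xi|^2\le D_k\le C(|\xi|+|\eta|)^m .
\end{equation}

\begin{lem}\label{energy}
For $k\le t_*/h$ we have $\int dv_{g_k}\le\Lambda+Ch$. Moreover,
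\begin{equation}\label{sum}
\sum_k\int\big(D_k+h|u_k|^2\big)\le\Lambda+Ch,
\end{equation}
and, pointwise a.e.,
\begin{equation}\label{defect}
|S(\eta)-P(\eta)|+|J(\eta)-1|+|e(\eta)-1|\le CR_k .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{tol1}, the singular values of $\xi$ lie in $[J(\xi),1]$, and
$e(\xi)\le1$. Taking $Y=w_k$ in \eqref{EL}, we obtain
$$
\int e(\eta)+\int D_k+h\int|u_k|^2=\int e(\xi)\le\int dv_{g_k}
\le\mu_{f_k}(\R^n)+h^2 .
$$
By \eqref{tol2} and $J\le e$, we have
$\mu_{f_{k+1}}(\R^n)\le\int e(\eta)+Ch^2$. Summing over $k$ proves the
first two claims.

The singular values of $\eta$ differ from $1$ by at most
$d=|\eta-\xi|+1-J(\xi)$. Hence the left side of \eqref{defect} is at most
$C(d+d^m)$. By \eqref{bregman}, $|\eta-\xi|^m\le CD_k$. Where
$J(\xi)\ge\frac12$, the same inequality gives $|\eta-\xi|\le C\sqrt{D_k}$.
Elsewhere $|\eta-\xi|\le1+|\eta-\xi|^m\le2(1-J(\xi))+CD_k$. In both cases
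$d+d^m\le CR_k$.
\end{proof}

\subsection{An estimate for large displacements}

The sum of the integrals of $D_k$ is bounded but need not be small, and
$w_k$ need not be uniformly small. The next lemma shows that their product
is nevertheless negligible.

\begin{lem}\label{jump}
$\displaystyle\sum_k\int\big(|w_k|R_k+|w_k|^2\big)\le Ch^{1/3}$.
\end{lem}

\begin{proof}
By \eqref{sum}, $\sum\int|w_k|^2\le Ch$, and then
$\sum\int|w_k|\sqrt{D_k}\le C\sqrt h$. Since $|w_k|$ is at most the
diameter of $B$, \eqref{tol1} gives $\sum\int|w_k|(1-J(\xi))\le Ch$. It
remains to estimate $\sum\int|w_k|D_k$.

Let $\sigma$ be smooth and nondecreasing, with $\sigma=0$ on $[0,1]$ and
$\sigma=1$ on $[2,\infty)$. For $\delta>0$ put
$\Phi(w)=\sigma(|w|/\delta)^mw$. The matrix $D\Phi$ is symmetric, and
$$
\sigma^m\,\mathrm{Id}\le D\Phi\le C\sigma^{m-1}\,\mathrm{Id}.
$$
Take $Y=\Phi(w_k)$ in \eqref{EL}. Since $u_k\cdot\Phi(w_k)\ge0$, we get
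$$
\int a(\eta)\langle\eta,D\Phi\,\eta\rangle
\le\int a(\eta)\langle\eta,D\Phi\,\xi\rangle .
$$
By the Cauchy--Schwarz inequality for the form $D\Phi$, the left side is
at most $\int a(\eta)\langle\xi,D\Phi\,\xi\rangle$. As $|\xi|^2\le m$,
$$
\int\sigma^m|\eta|^m\le C\int_{\{|w_k|>\delta\}}(\sigma|\eta|)^{m-2}.
$$
Young's inequality now yields
$$
\int_{\{|w_k|\ge2\delta\}}|\eta|^m\le C\int_{\{|w_k|>\delta\}}1
\le\frac C{\delta^2}\int|w_k|^2 .
$$
We have $D_k\le C(1+|\eta|^m)$ by \eqref{bregman}. Splitting the integrals
at $|w_k|=2\delta$, we conclude that
$\sum\int|w_k|D_k\le C\delta+Ch\delta^{-2}$. Choose $\delta=h^{1/3}$.
\end{proof}

\subsection{The discrete Brakke inequality}

For $0\le\varphi\in C^2(B)$, put
$$
\mathcal B_k(\varphi)=\int\Big(-\varphi(F_k)|u_k|^2
+u_k\cdot\big(\mathrm{Id}-P(\eta)\big)\nabla\varphi(F_k)\Big).
$$

\begin{pro}\label{discrete}
There are numbers $\epsilon_k\ge0$, independent of $\varphi$, such that
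$\sum_k\epsilon_k\le Ch^{1/3}$ and
$$
\mu_{f_{k+1}}(\varphi)-\mu_{f_k}(\varphi)\le h\,\mathcal B_k(\varphi)
+\epsilon_k\|\varphi\|_{C^2}.
$$
\end{pro}

\begin{proof}
Assume $\|\varphi\|_{C^2}=1$. By \eqref{tol2}, $J\le e$, $D_k\ge0$ and
$e(\xi)\le1$,
\begin{align*}
\mu_{f_{k+1}}(\varphi)&\le\int\varphi(F_k)\,e(\eta)+Ch^2\\
&\le\int\varphi(F_k)+\int\varphi(F_k)\,a(\eta)\langle\eta,dw_k\rangle
+Ch^2 .
\end{align*}
For the first integral, Taylor's formula and \eqref{tol1} give
$$
\int\varphi(F_k)\le\mu_{f_k}(\varphi)+\int w_k\cdot\nabla\varphi(F_k)
+C\int|w_k|^2+h^2 .
$$
For the second, take $Y=\varphi(F_k)w_k$ in \eqref{EL}:
$$
\int\varphi(F_k)\,a(\eta)\langle\eta,dw_k\rangle
=-h\int\varphi(F_k)|u_k|^2-\int w_k\cdot S(\eta)\nabla\varphi(F_k).
$$
By \eqref{defect}, replacing $S(\eta)$ with $P(\eta)$ costs at most
$C\int|w_k|R_k$. The inequality follows with
$\epsilon_k=Ch^2+C\int(|w_k|R_k+|w_k|^2)$, and Lemma \ref{jump} bounds the
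sum.
\end{proof}

\subsection{Passage to the limit}

We now prove Theorem \ref{flow}. Steps 1 and 3 follow the pattern of
\cite{I1,I2}. Write $\mu^h_t$ for the area measure of $f^h_t$, and let
$k=\lfloor t/h\rfloor$.

\smallskip
{\bf Step 1.} Convergence of the measures.

If $\varphi>0$ on $B$, then
$\mathcal B_k(\varphi)\le\int(|\nabla\varphi|^2/4\varphi)(F_k)\le C$. By
Proposition \ref{discrete}, the function $\mu^h_t(\varphi)-Ct$ differs on
$[0,t_*]$ from a bounded nonincreasing function by at most $Ch^{1/3}$.
Apply Helly's theorem to a countable family of such $\varphi$ whose span
is dense in $C^0(B)$, and let $t_*$ run through the integers. A diagonal
subsequence satisfies $\mu^h_t\to\mu_t$ for every $t\ge0$.

\smallskip
{\bf Step 2.} The limit at a fixed time.

Put $G_h(t)=\int(|u_k|^2+D_k/h)$. By \eqref{sum},
$\int_0^{t_*}G_h\,dt\le\Lambda+Ch$. Fix $t$ and any subsequence along
which $G_h(t)$ is bounded. Then $\int R_k\to0$ and $\int|w_k|^2\to0$.
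By \eqref{defect}, both $\mu_{F_k}$ and $(F_k)_*dv_{g_k}$ converge to
$\mu_t$, and the maps $F_k$ satisfy the hypotheses of Theorem
\ref{compact}. A rectifiable varifold is determined by its weight. Hence
$V_{F_k}$ converges, along the whole subsequence, to an integral varifold
$V_t$ with weight $\mu_t$.

By \eqref{deltaV}, $|\delta V_t(X)|\le C\|X\|_{L^2(\mu_t)}$. Thus
$\delta V_t=-H\mu_t$ with $H\in L^2(\mu_t)$, and
\begin{equation}\label{weakH}
\int u_k\cdot X(F_k)\to\int H\cdot X\,d\mu_t
\quad\text{for all continuous }X .
\end{equation}
Using $|u_k|^2\ge2u_k\cdot X(F_k)-|X(F_k)|^2$ and letting $X\to H$ in
$L^2(\mu_t)$, we find
\begin{equation}\label{lsc}
\int\varphi|H|^2d\mu_t\le\liminf\int\varphi(F_k)|u_k|^2 .
\end{equation}
Let $P_x$ be the projection onto the tangent plane of $V_t$ at $x$. For a
continuous matrix field $Q$, the varifold convergence and \eqref{defect}
give
$$
\int|P(\eta)-Q(F_k)|^2\to\int|P_x-Q(x)|^2d\mu_t .
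$$
The right side can be made arbitrarily small by the choice of $Q$. With
\eqref{weakH} and the $L^2$ bound for $u_k$, this shows that the second
term of $\mathcal B_k(\varphi)$ converges to
$\int H\cdot\nabla^\perp\varphi\,d\mu_t$. Therefore
\begin{equation}\label{usc}
\limsup\mathcal B_k(\varphi)\le\int\big(-\varphi|H|^2
+H\cdot\nabla^\perp\varphi\big)d\mu_t .
\end{equation}
By Fatou's lemma, $\int_0^\infty\liminf_hG_h\,dt\le\Lambda$. So this step
applies at a.e.\ $t$, and \eqref{lsc} gives
$\int_0^\infty\!\int|H|^2d\mu_t\,dt\le\Lambda$.

\smallskip
{\bf Step 3.} Brakke's inequality.

Let $\varphi(x,r)\ge0$ be smooth, and let $s<t<t_*$. Put
$b_h(r)=\mathcal B_{\lfloor r/h\rfloor}(\varphi(\cdot,r))$ and
$I_h=[h\lfloor s/h\rfloor,h\lfloor t/h\rfloor)$. Apply Proposition
\ref{discrete} to $\varphi(\cdot,(k+1)h)$ and sum over $k$. Changing the
time argument of $\varphi$ by at most $h$ changes $\mathcal B_k$ by at
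most $Ch(1+G_h)$. Hence
\begin{equation}\label{before}
\mu_t(\varphi(\cdot,t))-\mu_s(\varphi(\cdot,s))\le
\int_s^t\mu_r(\partial_t\varphi)\,dr+\limsup_{h\to0}\int_{I_h}b_h\,dr .
\end{equation}
Fix $\epsilon>0$. Since $b_h\le C\sqrt{G_h}$, the functions
$b_h-\epsilon G_h$ are uniformly bounded above. By Fatou's lemma,
$$
\limsup_{h\to0}\int_{I_h}b_h\,dr\le\epsilon\Lambda
+\int_s^t\limsup_{h\to0}\,(b_h-\epsilon G_h)\,dr .
$$
At a given $r$, the last upper limit is either $-\infty$ or is attained
along a subsequence on which $G_h(r)$ is bounded. In the second case
\eqref{usc} applies. Inserting this in \eqref{before} and letting
$\epsilon\to0$ gives \eqref{brakke}. This proves (1).

\smallskip
{\bf Step 4.} Continuity of cycles.

The affine homotopy from $f_k$ to $f_{k+1}$ gives a chain with boundary
$(f_{k+1})_\#Z-(f_k)_\#Z$. Its mass is at most
$$
q\int|f_{k+1}-f_k|\,(1+|df_{k+1}|)^m
\le C(m)\,q\int|w_k|(1+D_k)+Cqh^2,
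$$
by \eqref{tol2} and \eqref{bregman}. Using \eqref{sum}, the
Cauchy--Schwarz inequality and Lemma \ref{jump}, we obtain
$$
\mathcal F\big((f^h_t)_\#Z-(f^h_s)_\#Z\big)
\le C(m)\,q\,\Lambda\,(|t-s|+h)^{1/2}+Cqh^{1/3}.
$$
These cycles lie in $B$, and their mass measures are at most $q\mu^h_t$.
By the compactness theorem for integral and mod $p$ cycles
\cite[4.2.17, 4.2.26]{F}, a subsequence converges at every rational time.
The estimate extends the convergence to all times. There are only
countably many $Z$, so one subsequence serves for all of them. Lower
semicontinuity of mass completes the proof of (2).

\smallskip
{\bf Step 5.} Agreement with the classical flow.

Ambrosio and Soner \cite{A-S} proved that, in any codimension, a Brakke
flow is supported in the level set flow of its initial support. They also
proved that the level set flow of a closed submanifold is its classical
flow as long as that is smooth and embedded. Hence $\mu_t$ is supported in
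$M_t$ for $t<T_*$.

Let $Z$ be the fundamental cycle of $M$ mod $2$. By the constancy theorem,
$T_t$ is a sum of components of $M_t$. It is continuous in the flat norm
and contains every component at $t=0$, so it does so for all $t<T_*$. By
(2), $\mu_t$ dominates the area measure of $M_t$.

For a.e.\ $t$, the vector $H$ is normal to $M_t$, by Brakke's
perpendicularity theorem for integral varifolds \cite{Br}. Testing with
tangential fields shows that the multiplicity of $\mu_t$ is constant on
each component. So $H$ is the classical mean curvature $H_{M_t}$. Now
\eqref{brakke}, with $\varphi=1$ on $B\times[0,t]$, gives
$$
\mu_t(\R^n)\le|M_0|-\int_0^t\!\!\int_{M_r}|H_{M_r}|^2\,dr=|M_t| .
$$
Thus $\mu_t$ equals the area measure of $M_t$, and (3) follows. \qed

\section{Appendix}

We include proofs of the two known lemmas used in Section 2. The first is
due to Serre \cite{Se}, who states it with $L$ a ball. The proof is his.

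\begin{lem}\label{serre}
Let $A$ be a compactly supported measure on $\R^m$ with values in the
nonnegative symmetric matrices. Let $A_0$ be the density of its absolutely
continuous part, and let $L$ be a convex body. Then
$$
m|L|^{\frac1m}\Big(\int(\det A_0)^{\frac1{m-1}}\Big)^{\frac{m-1}m}
\le\sup_{X\in C^1(\R^m,L)}\int DX:dA .
$$
\end{lem}

\begin{proof}
Let $A_\epsilon=A*\kappa_\epsilon$, where $\kappa_\epsilon$ is a standard
mollifier. Put $\rho=(\det A_\epsilon)^{1/(m-1)}$ and $I=\int\rho$. The
right side of the inequality is nonnegative, so we may assume $I>0$. By
the theorems of Brenier and McCann \cite{Bre,M}, there is a convex
function $\psi$ on $\R^m$ with $\nabla\psi\in L$, whose pointwise Hessian
satisfies $\det D^2\psi=|L|\rho/I$ a.e.\ on $\{\rho>0\}$. The
arithmetic-geometric mean inequality gives
$$
A_\epsilon:D^2\psi\ge m\,(\det A_\epsilon\det D^2\psi)^{1/m}
=m\,(|L|/I)^{1/m}\rho .
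$$
The singular part of the distributional Hessian of $\psi$ is nonnegative.
Integrating, we get
$m|L|^{1/m}I^{1-1/m}\le\int D(\kappa_\epsilon*\nabla\psi):dA$. The field
$\kappa_\epsilon*\nabla\psi$ takes values in $L$. Since
$A_\epsilon\to A_0$ a.e., Fatou's lemma finishes the proof.
\end{proof}

The second is a form of Allard's strong constancy lemma \cite{A2}.

\begin{lem}\label{constancy}
Let $U\subset\R^m$ be a ball, and let $0\le N_k\in L^1(U)$ converge weakly
as measures to a constant $\theta$. Suppose that
$\nabla N_k=\dv E_k+b_k$, where the measures $E_k$ and $b_k$ tend to zero
in total variation. Then $N_k\to\theta$ locally in measure.
\end{lem}

\begin{proof}
Let $\zeta\in C_c^\infty(U)$, and let $\Gamma$ be the fundamental solution
of the Laplacian. Then
$$
\nabla\big(\zeta(N_k-\theta)\big)=c_k+\dv(\zeta E_k),\qquad
c_k=(N_k-\theta)\nabla\zeta+\zeta b_k-E_k\nabla\zeta,
$$
and therefore
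$$
\zeta(N_k-\theta)=\partial_i\Gamma*c_k^i
+\partial_i\partial_j\Gamma*(\zeta E_k^{ij}).
$$
The measures $c_k$ are bounded, are supported in a fixed compact set, and
tend weakly to zero. Since $\nabla\Gamma\in L^1_{loc}$, the first term on
the right tends to zero in $L^1_{loc}$. The identity shows that the second
term is a locally integrable function. By the Calder\'on--Zygmund weak
type $(1,1)$ estimate, applied to its mollifications, its weak $L^1$
quasinorm is at most $C\|\zeta E_k\|$. Hence it tends to zero in measure.
\end{proof}

\end{document}
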